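\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Loc}{Loc}
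\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}

\begin{document}
\title{Stochastic quantisation of three-dimensional quadratic gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct, up to its explosion time, the Langevin dynamic of the action $\int(|\Ric|^2+b\Scal^2)$ for Riemannian metrics on the three-dimensional torus. This is a quasilinear singular stochastic PDE of fourth order, driven by a noise which is white with respect to the solution itself. Its gauge group is the diffeomorphism group, and power counting allows divergences up to four loops. We show that, apart from a gauge term, the only counterterms required are multiples of $g$, $\Ric$ and $\Scal g$, and that the renormalised solution is diffeomorphism covariant in law. The result holds for every noise strength and throughout the parabolic range $b>-3/8$.
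\end{abstract}

\tableofcontents

\section{Introduction}

Gerencs\'er and Hairer \cite{GH} showed that quasilinear singular SPDEs with function-valued solutions can be solved in great generality, but left open what their counterterms look like. For scalar equations of second order, local counterterms have since been obtained in a number of settings \cite{Ger,OSSW,LOTT,BHK,BGN}. Over the same period the semilinear theory has reached the gauge theories for which Parisi and Wu \cite{PW} invented stochastic quantisation. Gauge covariant Yang--Mills dynamics were constructed in dimensions two and three in \cite{CCHS2,CCHS3}, and the two-dimensional Yang--Mills--Higgs measure in \cite{BCHZ}.

The two lines of work meet in gravity. There the unknown is a metric, which supplies both the coefficients of the leading operator and the covariance of the noise, and gauge transformations move the points of the underlying space. The corresponding Langevin equations have long been studied in physics \cite{Rum,ChH}. The closest rigorous result is due to Dub\'edat and Shen \cite{DS}, who used Dirichlet forms to build a weak stochastic Ricci flow within a fixed conformal class on a surface. We know of no construction in higher dimension, where the whole metric has to be dynamical.

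Here we give such a construction on $\T^3=\R^3/\mathbf Z^3$ for the action
\[
S(g)=\int_{\T^3}\big(|\Ric_g|_g^2+b\Scal_g^2\big)\,d\mathrm{vol}_g\;,\qquad b>-\tfrac38\;.
\]
In three dimensions these two terms span the quadratic curvature invariants. See \cite{MO} for the physics of the model and \cite{Str,Bou} for deterministic gradient flows of this type. For this problem locality of the counterterms is not enough. One has to show that they are geometric, and that no finite violation of diffeomorphism invariance survives in the limit.

Write a metric as $g=e^\top e$, with $e$ upper triangular with positive diagonal, and set $\sigma(g)h=(\det g)^{-1/4}e^\top he$. Then $\sigma(g)$ is an isometry from the flat $L^2$ space of symmetric matrices onto the space $L^2(g)$ of symmetric tensors. If $\xi$ is a space-time white noise with values in the symmetric matrices, the Langevin equation formally reads
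\begin{equation}\label{e:formal}
\partial_tg=-\grad S(g)+\theta\,\sigma(g)\xi\;,
\end{equation}
where the gradient is taken in $L^2(g)$ and $\theta\in\R$. One expects $g$ to have H\"older regularity just below $1/2$, while $\grad S$ contains terms like $g^{ij}g^{kl}\partial_{ijkl}g$ and $(\partial^2g)^2$.

We fix the gauge by a fourth-order DeTurck term, as in \cite{BH,Bou}, and smooth the noise covariantly, in the spirit of \cite{ChH}. Let $\Delta_g$ be the connection Laplacian and $\cL$ the Lie derivative. Treating the coordinates $x^i$ as scalar functions, set
\[
V^i=\Delta_g^2x^i-c_3\Delta_gx^i\;,\qquad \cD_t=\partial_t-\cL_V\;.
\]
For $\eps\in(0,1]$, let $g^\eps$ be the first component of the solution to
\begin{equation}\label{e:reg}
\begin{aligned}
\cD_tg&=-\grad S(g)+c_0\,g+c_1\Ric_g+c_2\Scal_g g+\eps^{-4}p\;,& g(0)&=g_0\;,\\
(\cD_t+\Delta_g^2+\eps^{-4})p&=\theta\,\sigma(g)\xi\;,& p(0)&=0\;.
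\end{aligned}
\end{equation}
This system is classically well-posed, and $\eps^{-4}p$ is the noise smoothed at scale $\eps$. The constant $c_3$ enters only through the gauge. Throughout, $\cC^r$ denotes the H\"older--Besov space for the scaling in which time has weight $4$.

\begin{theorem}\label{t:main}
Let $b>-3/8$. There are deterministic constants $c_0^\eps,\dots,c_3^\eps$, polynomial in $\theta^2$, such that the following holds for every $\theta\in\R$ and every smooth metric $g_0$.
\begin{enumerate}
\item[(i)] There are a random time $\tau\in(0,\infty]$ and metrics $(g_t)_{t<\tau}$ such that, for all $t>0$ and $\kappa<1/2$, one has $g^\eps\to g$ in probability in $\cC^\kappa([0,t]\times\T^3)$ on the event $\{t<\tau\}$. If $\tau<\infty$, then $g$ has no continuous positive definite extension to $[0,\tau]\times\T^3$.
\item[(ii)] Let $Y_0$ be a smooth diffeomorphism of $\T^3$ and let $(\tilde g,\tilde\tau)$ be the limit started from $(Y_0)_*g_0$. One can couple $g$ and $\tilde g$ so that
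\[
\tilde g_t=(Y_t)_*g_t\qquad\text{for all }t<\tau\wedge\tilde\tau\wedge\tau_Y\;.
\]
Here $(Y_t)_{t<\tau}$ is a random continuous path of $C^1$ maps of $\T^3$ starting at $Y_0$, and $\tau_Y>0$ is the first time at which it fails to be a diffeomorphism.
\end{enumerate}
\end{theorem}

Statement (i) includes that the probability of $g^\eps$ exploding before time $t<\tau$ tends to $0$.

\begin{remark}
The proof gives $c_0^\eps=O(\eps^{-3-\delta})$ and $c_1^\eps,c_2^\eps,c_3^\eps=O(\eps^{-1-\delta})$ for all $\delta>0$. It also shows that, on a short time interval, $g$ is almost surely analytic in $\theta$ near $0$. Its first Taylor coefficient solves the linearisation of the gauge-fixed equation \eqref{e:formal}, so the noise does survive in the limit. An Einstein--Hilbert term and a cosmological constant may be included in $S$, see Remark~\ref{r:finite}.
\end{remark}

\begin{remark}
Like the three-dimensional Yang--Mills result \cite{CCHS3}, the theorem is local in time. We do not construct an invariant measure. We also treat only smooth initial data, so we do not restart the process in a new gauge at time $\tau$ or $\tau_Y$.
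\end{remark}

The analytic part of the proof is a renormalisation group argument. It takes from Kupiainen \cite{Kup} the use of analyticity to control remainders, from Duch \cite{Duch} (see also \cite{CF}) the inductive estimation of an effective force, and from \cite{GH} the use of stochastic objects parametrised by the frozen coefficient. To adapt these ideas to a quasilinear system, we separate scales by tying the solution to a slowly varying background with a mass term. The arguments for covariance are modelled on \cite{BGHZ,CCHS2}.

The article is organised as follows. Section~\ref{s:cov} enlarges \eqref{e:reg} to a system on which changes of gauge act as a symmetry. Section~\ref{s:eff} introduces effective equations for this system and estimates their Taylor coefficients in $\theta$, using local but possibly non-geometric counterterms. Section~\ref{s:sum} deduces convergence of the solutions. Section~\ref{s:ward} shows that the counterterms can be taken to be geometric. We use without comment the multiplication theorem in $\cC^r$ and Kolmogorov's criterion \cite{H0}, Schauder theory for Petrovskii parabolic systems \cite{Eid}, and the fact that in a finite sum of Wiener chaoses convergence in probability implies convergence in $L^2$ \cite{Jan}.

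\section{A covariant formulation}\label{s:cov}

The field $V$ is chosen so that the coordinates $x^i$ solve
\begin{equation}\label{e:Y}
\cD_tY=-\Delta_g^2Y+c_3\Delta_gY\;.
\end{equation}
Other solutions of this linear equation describe other gauges, so we add one to the unknowns. A map of $\T^3$ lifts to $Y=Jx+Z$ with $J$ a constant matrix and $Z$ periodic. We write $u=(g,Z)$ or $u=(g,Y)$ as convenient, and set
\begin{align*}
P(u)&=\big(\partial_tg+\grad S(g)-\cL_{\Delta_g^2x}\,g\;,\ \partial_tZ+\Delta_g^2Z-(\Delta_g^2x^i)\partial_iZ\big)\;,\\
H_g&=\partial_t-\cL_{\Delta_g^2x}+\Delta_g^2\;.
\end{align*}
Each term of $P(u)-\partial_tu$ is an analytic function of $g$ times a product of spatial derivatives of $u$ of total order four. The variable $Z$ appears there only in the second component, linearly, and with at least two derivatives. We write $L_v=DP(v)$ and $Q_v(w)=P(v+w)-P(v)-L_vw$.

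\begin{lemma}\label{l:par}
For constant $v$, the operator $L_v$ is parabolic in the sense of Petrovskii.
\end{lemma}

\begin{proof}
By a linear change of coordinates we may take $g=\Id$. Fix a frequency $k\neq0$ and let $\Pi$ be the projection onto $k^\perp$. The Hessian of $S$ vanishes on tensors $\cL_X\Id$. On their orthogonal complement $\{h=\Pi h\Pi\}$, the linearised Ricci tensor is $\frac12(|k|^2h+k\otimes k\tr h)$. The linearisation of $\grad S$ there is thus $|k|^4(\frac12h+(\frac12+2b)\Pi\tr h)$, with eigenvalues $\frac12|k|^4$ and $(\frac32+4b)|k|^4$.

The gauge term takes values in the tensors $\cL_X\Id$. For $h=\cL_X\Id$ the linearisation of $\Delta_g^2x$ is $-\Delta^2X$, so the symbol acts on these tensors as $|k|^4$. It acts in the same way on $Z$. The symbol is therefore block triangular with positive eigenvalues.
\end{proof}

Let $\mathsf B$ be the group of upper triangular matrices with positive diagonal. It acts by linear changes of $x$, the components of $Z$ being scalars. Let $\cV=\cV_0\oplus\cV_2$ be the space of $\mathsf B$-equivariant local expressions
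\[
C(u)=\big(C^g(g)\,,\ a^{ij}(g)\partial_i\partial_jZ\big)\;,
\]
where $a$ is symmetric and each term of $C^g$ is a function of $g$ times a product of spatial derivatives of $g$ of total order $0$ or $2$. The grading is by the number of derivatives. Since $\mathsf B$ acts simply transitively on positive definite matrices, $\cV$ is finite-dimensional and its coefficients are analytic. The subspace $\cV_\cov$ consists of the expressions
\[
\big(c_0g+c_1\Ric_g+c_2\Scal_gg-c_3\cL_{\Delta_gx}\,g\,,\ c_3g^{ij}\partial_i\partial_jZ\big)\;.
\]
With $\ell(C)=\frac13\tr a(\Id)$, we consider for $C\in\cV$ the system
\begin{equation}\label{e:sys}
P(u)=C(u)+\eps^{-4}(p,0)\;,\qquad \big(H_g+\ell(C)\cL_{\Delta_gx}+\eps^{-4}\big)p=\theta\sigma(g)\xi\;,
\end{equation}
with $u(0)$ smooth and $p(0)=0$. For $C\in\cV_\cov$ this is exactly \eqref{e:reg} together with \eqref{e:Y}.

Almost surely $\xi\in\cC^{-29/8}$ locally. All products in \eqref{e:sys} are classical for $(u,p)\in\cC^{15/4}\times\cC^{3/8}$, because $15/4>29/8$. The usual contraction argument gives a unique maximal solution in this class. By Schauder estimates $g\in\cC^{35/8}$ for $t\ge0$. The equation for $Y$ contains only two derivatives of $g$, so $Y\in\cC^{51/8}$.

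When $Y$ is a diffeomorphism, set $\Psi(g,Y)=(Y_*g,Y^{-1})$.

\begin{lemma}\label{l:cov}
Let $C\in\cV_\cov$ and let $u$ solve \eqref{e:sys}, with $Y_0$ a diffeomorphism. There is a white noise $\tilde\xi$ such that $(\Psi(u),Y_*p)$ solves \eqref{e:sys} driven by $\tilde\xi$, for as long as $u$ exists and $Y$ is a diffeomorphism.
\end{lemma}

\begin{proof}
Write $\tilde g=Y_*g$. For a time-dependent tensor $f$, the chain rule gives $Y_*\cD_tf=(\partial_t-\cL_{\tilde V})Y_*f$, where by \eqref{e:Y}
\[
\tilde V=-(\cD_tY)\circ Y^{-1}=\Delta_{\tilde g}^2x-c_3\Delta_{\tilde g}x\;.
\]
The regularity of $Y$ suffices to apply this to $f=p$. So $Y_*$ takes $\cD_t$ to the corresponding operator for $\tilde g$. All other operators in \eqref{e:reg} and \eqref{e:Y} are natural, and $Y^{-1}=Y_*x$. Hence the transformed fields solve the system with noise $\tilde\xi=U_t\xi$, where $U_t=\sigma(\tilde g_t)^{-1}(Y_t)_*\sigma(g_t)$.

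The operators $U_t$ are adapted and unitary on $L^2$. For a test function $\varphi$, the path $U_t^*\varphi$ is H\"older continuous in $L^2$ with exponent larger than $1/2$, so its pathwise pairing with $\xi$ is an It\^o integral. Setting $U_t=\Id$ after the stopping time in the statement, L\'evy's characterisation shows that $\tilde\xi$ is white.
\end{proof}

\begin{lemma}\label{l:class}
An element $C\in\cV$ belongs to $\cV_\cov$ if and only if $D\Psi(u)\,C(u)=C(\Psi u)$ for all smooth $u=(g,Y)$ on $\T^3$ with $Y$ a diffeomorphism.
\end{lemma}

\begin{proof}
If $C\in\cV_\cov$, apply Lemma~\ref{l:cov} with $\theta=0$, once to $C$ and once to $0$, and subtract the time derivatives at $t=0$.

Conversely, let $X=Y^{-1}$. Differentiating $X\circ Y=\mathrm{id}$ twice shows that the second component of $D\Psi(u)C(u)$ is $(Y_*a(g))^{ij}\partial_i\partial_jX$. Every invertible jet at a point is the jet of a diffeomorphism of $\T^3$, so the identity forces $Y_*a(g)=a(Y_*g)$. Thus $a(g)=c_3g^{-1}$, and after subtracting an element of $\cV_\cov$ we may assume $a=0$.

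The first component of the identity then reads $Y_*C^g(g)=C^g(Y_*g)$. In normal coordinates, $C^g(g)$ is therefore an $O(3)$-equivariant affine function of the curvature tensor. In dimension three the latter is determined by $\Ric$, so $C^g$ is a combination of $g$, $\Ric$ and $\Scal g$.
\end{proof}

\section{Effective equations with background dependence}\label{s:eff}

From now on $C=\sum_{n\in\{2,4,6,8\}}\theta^nC^{(n)}$, with $C^{(n)}\in\cV$ depending on $\eps$. A superscript $(n)$ always denotes the coefficient of $\theta^n$. A bound containing $\mu^{a-}$ is one that holds with $\mu^{a-\delta}$ for every $\delta>0$.

\subsection{Linear estimates}

We work on $\R^{1+3}$, with $z=(t,x)$, $|z|=|t|^{1/4}+|x|$ and $\mu\cdot z=(\mu^4t,\mu x)$. Let $\mu_k=2^{-k}$ and $\lambda_k=\mu_k^{-4}$, and define $K$ by $\mu_{K+1}<\eps\le\mu_K$. Fix a smooth $\chi$ equal to $1$ on the ball $B(0,1)$ and supported in $B(0,2)$, and set
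\begin{gather*}
\|f\|_{r,k}=\|f(\mu_k\,\cdot)\|_{\cC^r}\;,\qquad |f|_{r,k,z}=\|\chi f(z+\mu_k\,\cdot)\|_{\cC^r}\;,\\
|f|_{r,k,z,A}=\sup_{z'}\,(1+|z-z'|/\mu_k)^{-A}|f|_{r,k,z'}\;,\qquad [f]_k=\mu_k\|\nabla f\|_{13/4,k}+\mu_k^4\|\partial_tf\|_{1/4,k}\;.
\end{gather*}
For $r>0$ we take the $\cC^r$ norm to be a sum of homogeneous seminorms, so that $[f]_{k+1}\le\frac12[f]_k$.

Fix a compact convex set $\fK$ of positive definite matrices with $\Id$ in its interior. The set of backgrounds $\cU_k(\rho)$ consists of the complex-valued $v=(g,Z)\in\cC^{17/4}$ with
\[
\sup_z\mathrm{dist}(g(z),\fK)<\rho\;,\qquad [g]_k<\rho\;,\qquad [Z]_k<\rho\;.
\]
It is open, convex, and contained in $\cU_{k+1}(\rho)$. A map is \emph{causal} if its output up to any time depends only on its input up to that time.

\begin{lemma}\label{l:res}
There is $\rho_0>0$ such that, for $v\in\cU_k(\rho_0)$ and $r\in\{\frac14,\frac{15}4,\frac{17}4\}$, the operator $L_v+\lambda_k\colon\cC^r\to\cC^{r-4}$ is invertible. The inverse is causal and holomorphic in $v$, and for every $A\ge0$
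\[
|(L_v+\lambda_k)^{-1}f|_{r,k,z}\lesssim\mu_k^4|f|_{r-4,k,z,A}\;.
\]
The same holds for $H_g+\eps^{-4}$, with $k=K$ and $r=\frac38$.
\end{lemma}

\begin{proof}
By scaling, take $k=0$. For constant $v$, Lemma~\ref{l:par} shows that the inverse is a causal Fourier multiplier of order $-4$, uniformly on a complex neighbourhood of $\fK$. For general $v$, the coefficients of the derivatives of order $m$ in $L_v$ lie in $\cC^{m+1/4}$, and have norm $O(\rho_0)$ if $m<4$. The leading coefficients vary by $O(\rho_0^{1/2})$ on Euclidean balls of radius $O(\rho_0^{-1/2})$.

Take a partition of unity $\chi_i$ on such balls, with centres $z_i$, and cutoffs $\tilde\chi_i$ with $\tilde\chi_i\chi_i=\chi_i$, all with derivatives $O(\rho_0^{1/2})$. Then $\sum_i\tilde\chi_i(L_{v(z_i)}+1)^{-1}\chi_i$ is a causal two-sided inverse up to an error $O(\rho_0^{1/2})$, and a Neumann series gives the inverse. Conjugation by $e^{\omega}$, where $\omega$ has small derivatives, is again a small perturbation. Taking for $\omega$ a small multiple of the truncated and smoothed Euclidean distance to $z$ gives exponential off-diagonal decay, and hence the bound. The proof for $H_g$ is the same.
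\end{proof}

We take $\rho_0$ so small that all our coefficients are bounded and holomorphic within distance $\rho_0$ of $\fK$.

\subsection{The recursion}

An \emph{environment} consists of a time interval $I$ and the noise $\zeta=\one_I\xi'$, where $\xi'$ is white either on $\R^{1+3}$ or on $\R\times\T^3$. In a given environment, we replace $\xi$ by $\zeta$ and $C(u)$ by $\one_IC(u)$ in \eqref{e:sys}. The \emph{empty} environment has $I=\emptyset$. The \emph{stationary} one has $I=\R$ and non-periodic noise.

Write $\mathcal E(u)=P(u)-\one_IC(u)-\eps^{-4}(p,0)$, with $p$ determined from $u$ by the second equation of \eqref{e:sys}. For $0\le k\le K$ we look for a map $v\mapsto W_k[v]$ such that
\begin{equation}\label{e:pin}
\mathcal E(v+W_k[v])=P(v)-\lambda_kW_k[v]\;.
\end{equation}
Any solution of the \emph{effective equation} $P(v)=\lambda_kW_k[v]$ then yields a solution $v+W_k[v]$ of \eqref{e:sys}.

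At the finest scale we set $W_K[v]=w$, where $(w,p)$ solves
\begin{equation}\label{e:bare}
\begin{aligned}
(L_v+\lambda_K)w&=\eps^{-4}(p,0)+\one_IC(v+w)-Q_v(w)\;,\\
(H_g+\eps^{-4})p&=\theta\sigma(\hat g)\zeta-(H_{\hat g}-H_g)p-\ell(C)\cL_{\Delta_{\hat g}x}\,p\;.
\end{aligned}
\end{equation}
Here $g$ and $\hat g$ are the metric components of $v$ and $v+w$. For $k<K$ we define $y=y_k[v]$ and $W_k[v]$ by
\begin{equation}\label{e:step}
(L_v+\lambda_k)y=(\lambda_{k+1}-\lambda_k)W_{k+1}[v+y]-Q_v(y)\;,\qquad W_k[v]=y+W_{k+1}[v+y]\;.
\end{equation}
Identity \eqref{e:pin} for $k=K$ is \eqref{e:bare}. It passes from $k+1$ to $k$ because \eqref{e:step} gives $P(v+y)-\lambda_{k+1}W_{k+1}[v+y]=P(v)-\lambda_kW_k[v]$.

Define the effective force by $\Xi_k[v]=(L_v+\lambda_k)W_k[v]$. From \eqref{e:bare} and \eqref{e:step} we get
\begin{equation}\label{e:sum}
\Xi_k[v]=\one_IC(v)+\sum_{j=k}^K\Gamma_j[v]\;,
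\end{equation}
where, for $j<K$ and with $y=y_j[v]$,
\begin{equation}\label{e:Gamma}
\begin{aligned}
\Gamma_j[v]&=\Xi_{j+1}[v+y]-\Xi_{j+1}[v]-(L_{v+y}-L_v)W_{j+1}[v+y]-Q_v(y)\;,\\
\Gamma_K[v]&=\eps^{-4}(p,0)+\one_I\big(C(v+w)-C(v)\big)-Q_v(w)\;.
\end{aligned}
\end{equation}

For the rest of this section we solve these equations in formal power series in $\theta$ without constant term. Each coefficient is a finite composition of local operations and of the inverses from Lemma~\ref{l:res}. In particular, its derivatives in $v$ make sense in directions of polynomial growth. It is translation covariant, vanishes in the empty environment, and is unchanged when a constant is added to $Z$. For $n\ge2$, the coefficient $\Gamma_j^{(n)}$ is built from coefficients of order less than $n$ only. For $j=K$ one sees this by substituting the equation for $p^{(n)}$.

\subsection{Quasi-local functionals}

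\begin{definition}\label{d:O}
Let $F$ be a random holomorphic map on $\cU_k(\rho_0)$, defined in every environment. For $\rho<\rho_0$ and $m,A\ge0$, let $N_z(F)$ be the smallest number such that
\[
|D^mF[v](h_1,\dots,h_m)|_{r,k,z}\le N_z(F)\prod_i|h_i|_{17/4,k,z,A}
\]
for all $v\in\cU_k(\rho)$ and all $h_i$. We write $F=O_k^r(M)$ if, for all $\rho,m,A$ and $q<\infty$,
\[
\|N_z(F)\|_{L^q}\lesssim M\;,\qquad\|N_z(F-\tilde F)\|_{L^q}\lesssim MR^{-A}\;.
\]
In the second bound $R\ge1$, and $\tilde F$ is the same map in any environment that agrees with the given one on $B(z,R\mu_k)$. The constants may not depend on $\eps$, $k$, $z$, $R$ or the environments. For fixed $k$, we say that $F=F_\eps$ \emph{converges} if all $\sup_z\|N_z(F_\eps-F_{\eps'})\|_{L^q}$ tend to $0$ as $\eps,\eps'\to0$.
\end{definition}

For example, $\zeta=O_k^r(\mu_k^{-7/2})$ for $r<-7/2$.

\begin{lemma}\label{l:calc}
These bounds, and convergence, are preserved by the following operations.
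\begin{enumerate}
\item[(a)] Spatial derivatives, each costing $\mu_k^{-1}$, and products allowed by the multiplication theorem.
\item[(b)] The inverses of Lemma~\ref{l:res}, each gaining $\mu_k^4$.
\item[(c)] Substitutions $D^mF[v](F_1[v],\dots,F_m[v])$, where $F_i=O_k^{17/4}(M_i)$.
\end{enumerate}
In products and substitutions the sizes multiply.
\end{lemma}

\begin{proof}
Apply Leibniz's rule. The quantity $N_z$ of the result is bounded by sums, over points $z_i$ of a lattice of mesh $\mu_k$, of products of the $N_{z_i}$ of the factors. The weights in these sums decay like any desired power of $|z-z_i|/\mu_k$, since $A$ may be taken larger in the outer factor than in the inner ones. H\"older's inequality gives the first bound. For differences, change one factor at a time. This gives convergence directly. For the second bound, use the second bound for the changed factor when $|z-z_i|\le R\mu_k/2$, and the decay of the weights otherwise.
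\end{proof}

When passing to a much coarser scale, only the undifferentiated bound needs checking.

\begin{lemma}\label{l:scale}
Let $k\le j$, $r=-15/4$, $F=O_j^r(M)$ and $M'\gtrsim M(\mu_j/\mu_k)^4$. Suppose that, for all $\rho<\rho_0$ and $q$, the $L^q$ norm of $\sup_{v\in\cU_k(\rho)}|F[v]|_{r,k,z}$ is $O(M')$ uniformly in $z$. Then $F=O_k^r(M')$.
\end{lemma}

\begin{proof}
Split each $h_i$ into a part supported in $B(z,8\mu_k)$ and a part vanishing on $B(z,4\mu_k)$. The term containing only the first parts is $O(M')$ by Cauchy's estimate, applied with a slightly larger $\rho$.

For the other terms use the bounds at scale $j$ at the points of $B(z,2\mu_k)$. Passing to scale $k$ costs a fixed power of $\mu_k/\mu_j$. Increasing $A$ gains an arbitrary power, because one direction vanishes within distance $2\mu_k$ of these points. The same reasoning gives the second bound of Definition~\ref{d:O} for $R\ge4$. For $R<4$ it follows from the first bound.
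\end{proof}

Now let $F=O_j^{-15/4}(M)$ be one of the $\Gamma_j^{(n)}$. Given $v$ and $z$, let $h_d$, for $d=1,2,3$, be the homogeneous part of degree $d$ of the spatial Taylor expansion of $v$ at $z$. We define
\[
\Loc F[v](z)=\sum_{m=0}^3\frac1{m!}\sum_{d_1+\dots+d_m\le3}\E\,D^mF[v(z)](h_{d_1},\dots,h_{d_m})(z)\;,
\]
where $v(z)$ is viewed as a constant background and the expectation is taken in the stationary environment. By translation covariance each expectation is a polynomial in $x$ of degree at most $3$, so it can be evaluated at $z$. The expression $\Loc F$ is local, and the coefficients of its terms with $d$ derivatives are holomorphic functions of $g$ of size $O(M\mu_j^d)$.

The next lemma says that, once this local part is removed, $F$ averages like a white noise.

\begin{lemma}\label{l:loc}
For $k\le j$ one has $F-\one_I\Loc F=O_k^{-15/4}\big(M\mu_j^{7/2-}\mu_k^{-7/2}\big)$.
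\end{lemma}

\begin{proof}
Write $s=\mu_j/\mu_k$. Since $\one_I\Loc F=O_j^{-15/4}(M)$, it suffices to check the hypothesis of Lemma~\ref{l:scale}. All moments are finite, so suprema over the $O(s^{-7})$ cells of size $\mu_j$ in a ball of radius $2\mu_k$ cost only a factor $\mu_j^{0-}$. We leave such factors implicit.

Let $\phi$ be a test function of integral $1$ that annihilates the spatial monomials of degrees $1$ to $3$. Let $F^\flat[v]$ be the convolution of $F[v]$ with $\phi$, rescaled to scale $\mu_j$. Then $F-F^\flat$ has norm $O(Ms^{15/4})$ at scale $k$. Also $\Loc F^\flat=\Loc F$, since the convolution preserves polynomials of degree $3$. We may therefore work with $F^\flat$, whose values are functions.

For $v\in\cU_k(\rho)$ write $v=v(z)+h_1+h_2+h_3+h_4$. By Taylor's formula, $|h_d|_{17/4,j,z,4}\lesssim s^d$ for $d\le4$. Expanding $F^\flat$ to third order along the segment from $v(z)$ to $v$ gives, uniformly in $v$,
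\[
F^\flat[v](z)-\one_I\Loc F[v](z)=\sum_\beta U_\beta(g(z),z)\,(\partial v)^\beta(z)+O(Ms^4)\;.
\]
Here $(\partial v)^\beta$ runs over the products of spatial derivatives of total order $d\le3$, including the empty product. Moreover $U_\beta(c,z)=F_\beta(c,z)-\one_I\bar F_\beta(c)$, where $F_\beta(c,z)$ is a multiple of a derivative of $F^\flat$ at the constant metric $c$, in the directions of monomials centred at $z$, and $\bar F_\beta(c)$ is its stationary expectation.

We claim that, for a test function $\psi^\nu$ at scale $\nu\le1$, normalised in $L^1$,
\begin{equation}\label{e:clt}
\|U_\beta(c,\cdot)(\psi^\nu)\|_{L^q}\lesssim M\mu_j^{d-}\big(1\wedge(\mu_j/\nu)^{7/2}\big)\;.
\end{equation}
This is clear for $\nu\le\mu_j$. Otherwise take $R=\mu_j^{-\delta}$ with $\delta$ small. We may assume $R\mu_j<1/4$, since this excludes only finitely many $j$, for which the claim is trivial. Resample the noise outside $B(z,R\mu_j)$ and use the second bound of Definition~\ref{d:O} with $A$ large. This shows that $F_\beta(c,z)$ equals its conditional expectation given the noise in that ball, up to an error $O(M\mu_j^{d+4})$. The conditional expectations have range of dependence $2R\mu_j$. By the Marcinkiewicz--Zygmund inequality, their centred part contributes $M\mu_j^d(R\mu_j/\nu)^{7/2}$.

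It remains to treat the mean. If $B(z,R\mu_j)$ does not meet $\partial I\times\R^3$, the environment can be coupled to agree on this ball with the stationary or the empty one. Hence $\E U_\beta(c,z)=O(M\mu_j^{d+4})$. The remaining $z$ fill time slabs of thickness $O((R\mu_j)^4)$ and contribute $M\mu_j^d(R\mu_j/\nu)^4$. This proves \eqref{e:clt}.

By Kolmogorov's criterion, the moments of $|U_\beta(c,\cdot)|_{d-15/4,k,z}$ are bounded by $M\mu_j^ds^{\min(7/2,\,15/4-d)}$. Since $U_\beta$ is holomorphic in $c$, the mean value property gives
\[
U_\beta(g(z),z)=\int U_\beta(c,z)\,\varphi(g(z)-c)\,dc
\]
for a smooth radial $\varphi$ with small support. The function $\varphi(g-c)(\partial v)^\beta$ has $\|\cdot\|_{17/4-d,k}$ norm $O(\mu_k^{-d})$, uniformly in $v$. As $17/4>15/4$, it is a multiplier on $\cC^{d-15/4}$. The term $\beta$ is therefore $O(Ms^{d+\min(7/2,\,15/4-d)})=O(Ms^{7/2})$, uniformly in $v$.
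\end{proof}

\subsection{Choosing the counterterms}

\begin{lemma}\label{l:V}
For $n\ge2$, the expression $\Loc\Gamma_j^{(n)}$ belongs to $\cV$, does not depend on $\fK$, and vanishes for odd $n$.
\end{lemma}

\begin{proof}
Under $x\mapsto Bx$ with $B\in\mathsf B$, the factor $e$ becomes $eB$. Therefore $B^*(\sigma(g)\xi)=\sigma(B^*g)\xi^B$, where $\xi^B=(\det B)^{1/2}\xi(t,Bx)$ is white. The remaining terms of \eqref{e:bare} and \eqref{e:step} are $\mathsf B$-equivariant, and so is the definition of $\Loc$. Thus $\Loc\Gamma_j^{(n)}$ is equivariant, and is determined by derivatives at $g=\Id$.

The equations are also invariant under $x\mapsto-x$, which excludes terms with one or three derivatives, and under $(\theta,\xi)\mapsto(-\theta,-\xi)$, which excludes odd $n$. Finally, by induction, the metric component of every coefficient is independent of $Z$. Its second component is a scalar linear operator applied to $Z$ which annihilates affine functions of $x$. The local part of such an operator has the form $a^{ij}(g)\partial_i\partial_j$.
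\end{proof}

Let $\pi_n$ be the projection of $\cV$ onto $\cV^{(n)}=\bigoplus_{d\le4-n/2}\cV_d$. Thus $\cV^{(2)}=\cV^{(4)}=\cV$, $\cV^{(6)}=\cV^{(8)}=\cV_0$, and $\cV^{(n)}=0$ for $n>8$.

\begin{definition}
The family $C$ is \emph{admissible} if, for $n\in\{2,4,6,8\}$, one has $C^{(n)}\in\cV^{(n)}$ and
\begin{equation}\label{e:adm}
C^{(n)}+\sum_{j=0}^K\pi_n\Loc\Gamma_j^{(n)}\quad\text{converges as }\eps\to0\;.
\end{equation}
\end{definition}

The sum depends only on the $C^{(m)}$ with $m<n$. Hence admissible families exist, and any admissible choice of the first few orders can be completed.

\begin{proposition}\label{p:formal}
Let $C$ be admissible. For every $n\ge1$ and $k\le K$ one has $W_k^{(n)}=O_k^{1/4}(\mu_k^{n/2-})$, and $W_k^{(n)}$ converges for fixed $k$. The component of $C^{(n)}$ in $\cV_d$ is $O(\eps^{n/2+d-4-})$.
\end{proposition}

\begin{proof}
We prove by induction on $n$ the bound on $C^{(n)}$, together with
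\begin{gather*}
\Xi_k^{(n)}=O_k^{-15/4}(\mu_k^{n/2-4-})\;,\qquad y_k^{(n)}=O_k^{17/4}(\mu_k^{n/2-})\;,\\
w^{(n)}=O_K^{15/4}(\eps^{n/2-})\;,\qquad p^{(n)}=O_K^{3/8}(\eps^{n/2-})\;,
\end{gather*}
and the convergence of $\Xi_k^{(n)}$ and $y_k^{(n)}$ for fixed $k$. By Lemma~\ref{l:calc}, the bound on $p^{(n)}$ follows from the lower orders. Once $\Xi_k^{(n)}$ and $C^{(n)}$ are controlled, the same lemma applied to \eqref{e:bare} and \eqref{e:step} gives the claims for $W_k^{(n)}$, $y_k^{(n)}$ and $w^{(n)}$.

For $n=1$ we have $\Xi_k^{(1)}=(\sigma(g)\zeta-H_gp^{(1)},0)$ for every $k$. The first term satisfies the required bound. The moments of $\sup_v|p^{(1)}|_{1/4,k,z}$ are $O(\eps^{1/2-}(\mu_k/\eps)^{1/4})$. Lemma~\ref{l:scale} then gives $H_gp^{(1)}=O_k^{-15/4}(\eps^{1/4-}\mu_k^{-15/4})$, which satisfies the required bound and tends to $0$.

Let $n\ge2$. By \eqref{e:Gamma} and the induction hypothesis, $\Gamma_j^{(n)}=O_j^{-15/4}(\mu_j^{n/2-4-})$, and it converges for fixed $j$. By Lemma~\ref{l:loc}, the size of $\sum_{j\ge k}(\Gamma_j^{(n)}-\one_I\Loc\Gamma_j^{(n)})$ at scale $k$ is
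\[
\mu_k^{-7/2}\sum_{j\ge k}\mu_j^{(n-1)/2-}\lesssim\mu_k^{n/2-4-}\;.
\]
In view of \eqref{e:sum}, what is left of $\Xi_k^{(n)}$ is $\one_I$ times $C^{(n)}+\sum_{j\ge k}\Loc\Gamma_j^{(n)}$. The component of $\Loc\Gamma_j^{(n)}$ in $\cV_d$ is $O(\mu_j^{n/2+d-4-})$, and a unit element of $\cV_d$ has size $\mu_k^{-d}$ at scale $k$. If $n/2+d>4$, summing over $j\ge k$ gives the required bound. If $n/2+d\le4$, we use \eqref{e:adm} to rewrite this component as a convergent term minus the sum over $j<k$, which again gives the required bound. The estimate on $C^{(n)}$ also follows from \eqref{e:adm}.

In all these sums each term converges as $\eps\to0$, and the tails $j\to\infty$ are uniformly small. Hence $\Xi_k^{(n)}$ converges.
\end{proof}

\section{Summing the expansion}\label{s:sum}

We now solve \eqref{e:bare} and \eqref{e:step} as actual equations. Fix an admissible $C$, exponents $0<\bar\kappa<\kappa<\kappa'<1/2$, and $\rho=\rho_0/3$. We work in the periodic environment with $I=[0,T]$, and with periodic backgrounds.

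\begin{proposition}\label{p:sum}
Let $\gamma>0$ be small enough. Every sequence $\eps\to0$ has a subsequence along which the following holds almost surely. There are radii $\Theta_k>0$, independent of $\eps$ and increasing to infinity, such that $W_k$ is holomorphic on $\{|\theta|<\Theta_k\}\times\cU_k(\rho)$, is causal, vanishes for $t\le0$, and satisfies \eqref{e:pin} and
\[
\|W_k[v]\|_{1/4,k}\lesssim\gamma\mu_k^\kappa\;.
\]
Furthermore, $W_k[v]$ converges in $\cC^{1/4}$ and in $\cC^{\bar\kappa}\times\cC^{1+\bar\kappa}$, uniformly on $\{|\theta|\le\Theta_k/2\}\times\cU_k(\rho)$.
\end{proposition}

\begin{proof}
Write $\|W_k^{(n)}\|$ for the supremum of $\|W_k^{(n)}[v]\|_{1/4,k}$ over $\cU_k(2\rho)$. Cover $\R\times\T^3$ by cells of size $\mu_k$ and apply Proposition~\ref{p:formal}, comparing with the empty environment for cells far from $I$. We find that the moments of $\|W_k^{(n)}\|$ are $O(\mu_k^{n/2-})$, and that $W_k^{(n)}$ converges in probability in this norm. Consequently, for any $N$, the variable
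\[
X_\eps=1+\eps^{4-\kappa'}\|\zeta\|_{-29/8,K}+\max_{n\le N}\ \max_{k\le K}\ \mu_k^{-\kappa'}\|W_k^{(n)}\|^{1/n}
\]
converges in probability. A deterministic $N$ is chosen below. Pass to a subsequence along which $X_\eps$ and all the $W_k^{(n)}$ converge almost surely, and let $X=\sup X_\eps<\infty$. Set
\[
\Theta_k=\gamma X^{-1}\mu_k^{\kappa-\kappa'}\;,\qquad\rho_k=\rho(2-\mu_k^\kappa)\;.
\]
We show by downward induction on $k$ that, for a constant $A_0\ge4$,
\begin{equation}\label{e:ind}
\|W_k[v]\|_{1/4,k}\le A_0\gamma\mu_k^\kappa\qquad\text{for }|\theta|<\Theta_k\;,\quad v\in\cU_k(\rho_k)\;.
\end{equation}

Let $k=K$ and rescale \eqref{e:bare} to unit scale. The noise term has size $O(\gamma\eps^\kappa)$, and $C$ has size $O(\gamma^2\eps^{2\kappa})$ by Proposition~\ref{p:formal}. Substituting the second equation into the first gives a contraction on a ball of radius $O(\gamma\eps^\kappa)$ in $\cC^{15/4}\times\cC^{3/8}$. This fixes $A_0$, independently of small $\gamma$.

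Assume \eqref{e:ind} for $k+1$. If $v\in\cU_k(\rho_k)$ and $\|y\|_{17/4,k}\lesssim\gamma\mu_k^\kappa$, then $v+y$ lies at distance at least of order $\mu_k^\kappa$ from the complement of $\cU_{k+1}(\rho_{k+1})$. By Cauchy's estimate, $W_{k+1}$ has Lipschitz constant $O(\gamma)$ there. So \eqref{e:step} is a contraction, and for $|\theta|<\Theta_{k+1}$
\begin{equation}\label{e:crude}
\|y_k[v]\|_{17/4,k}+\|W_k[v]\|_{1/4,k}\le A_1A_0\gamma\mu_k^\kappa\;,
\end{equation}
with $A_1$ independent of $k$, $\gamma$ and $N$.

The factor $A_1$ is removed by shrinking the disc. Let $s=\Theta_k/\Theta_{k+1}=2^{\kappa-\kappa'}<1$. For $|\theta|<\Theta_k$, bound the first $N$ Taylor coefficients of $W_k$ using $X$, and the others by Cauchy's estimate and \eqref{e:crude}. This gives
\[
\|W_k[v]\|_{1/4,k}\le\sum_{n=1}^N(\gamma\mu_k^\kappa)^n+\frac{s^{N+1}}{1-s}A_1A_0\gamma\mu_k^\kappa\;.
\]
Choosing $N$ with $2A_1s^{N+1}\le1-s$ closes the induction. Holomorphy, causality and vanishing for $t\le0$ are preserved by all the iterations. Convergence in $\cC^{1/4}$ follows from \eqref{e:ind} and the convergence of every Taylor coefficient.

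For the last norm, set $v_k=v$ and $v_{j+1}=v_j+y_j[v_j]$, so that
\begin{equation}\label{e:tel}
W_k[v]=\sum_{j=k}^{K-1}y_j[v_j]+W_K[v_K]\;.
\end{equation}
The $j$th term is $O(\mu_j^\kappa)$ in $\|\cdot\|_{15/4,j}$. Write $v_j=(g_j,Z_j)$. The second component of $y_j[g_j,\alpha Z_j]$ is holomorphic in $|\alpha|<\rho_j/[Z_j]_j$ and vanishes at $\alpha=0$. By the Schwarz lemma, its norm at $\alpha=1$ is $O(\mu_j^\kappa[Z_j]_j)$. The same holds for $W_K$. It follows that
\[
[Z_{j+1}]_{j+1}\le\tfrac12\big(1+O(\mu_j^\kappa)\big)[Z_j]_j\;,
\]
so $[Z_j]_j\lesssim\mu_j/\mu_k$. For fixed $k$, the second component of the $j$th term of \eqref{e:tel} is therefore $O(\mu_j^{1+\kappa})$. Hence $W_k[v]$ is bounded in $\cC^r\times\cC^{1+r}$ for every $r<\kappa$, and we conclude by interpolation.
\end{proof}

\begin{theorem}\label{t:conv}
Let $C$ be admissible and $u_0=(g_0,Z_0)$ smooth. Then the solutions $u^\eps$ of \eqref{e:sys} converge as in Theorem~\ref{t:main}(i), in $\cC^{\bar\kappa}\times\cC^{1+\bar\kappa}$ for every $\bar\kappa<1/2$. The time $\tau$ does not depend on $Z_0$ and satisfies the explosion criterion stated there.

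Moreover, there is a deterministic $T_0>0$ such that every Taylor coefficient of $u^\eps$ at $\theta=0$ converges in probability in these norms on $[0,T_0]$.
\end{theorem}

\begin{proof}
Choose a smooth $v_0$ on $\R\times\T^3$, bounded with all its derivatives and with uniformly positive metric, such that $v_0=u_0$ and $P(v_0)=0$ at $t=0$. Then $f=\one_{t<0}P(v_0)$ belongs to $\cC^{1/4}$. Let $\fK$ contain the values of its metric. We argue along a subsequence for which Proposition~\ref{p:sum} holds for all integers $T$ and an exhausting sequence of sets $\fK$.

Let $\rho'>0$ be small, depending on $\fK$. Take $k$ so large that $\Theta_k>2|\theta|$ and $v_0\in\cU_k(\rho')$, and drop the index $k$ from $\mu$, $\lambda$ and $W$. We solve
\begin{equation}\label{e:effective}
P(v)=\lambda W[v]+f
\end{equation}
in time steps of length $\mu^4$. Note that $v_0$ solves it for $t\le0$.

Suppose that $v_i\in\cU_k(\rho')$ solves \eqref{e:effective} for $t\le t_i=i\mu^4$, and that $t_{i+1}\le T$. Let $\eta(t)$ be a cutoff at scale $\mu$, equal to $1$ on $[t_i,t_{i+1}]$, and consider
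\[
\big(L_{v_i}+\lambda(1-\eta)\big)y=\eta\big(\lambda W[v_i+y]+f-P(v_i)\big)-Q_{v_i}(y)\;.
\]
The operator on the left is the conjugate of $L_{v_i}+\lambda$ by the bounded factor $\exp(\lambda\int_{-\infty}^t\eta)$. For $\rho'$ and $\gamma$ small, this equation is therefore a contraction in $\cC^{17/4}$, and its solution has size $O(\rho'+\gamma)$. In particular $v_i+y\in\cU_k(\rho/2)$. By causality $y$ vanishes for $t\le t_i$, so $v_i+y$ solves \eqref{e:effective} for $t\le t_{i+1}$.

Let $v_{i+1}$ equal $v_i+y$ up to time $t_{i+1}$. Extend it beyond by higher-order reflection, interpolated at scale $\mu$ to its value at $t_{i+1}$. The extension is linear, and both $[v_{i+1}]_k$ and the change in its values are controlled by the seminorm $[\,\cdot\,]_k$ on $\{t\le t_{i+1}\}$. By \eqref{e:pin} and uniqueness, $u^\eps=v_{i+1}+W[v_{i+1}]$ on $[0,t_{i+1}]$.

Run this procedure with the limiting $W$ and with $Z=0$, for as long as $v_i\in\cU_k(\rho')$. Each step is continuous in $(v_0,W)$, and the condition for continuing is open. Any time reached is therefore also reached for small $\eps$ and with a small multiple of $Z_0$, and $u^\eps$ converges up to that time. By linearity in $Z$, this holds for $Z_0$ itself. Let $\tau$ be the supremum of the times reached, over all $\fK$, $T$ and $k$. The first step can always be made, so $\tau>0$.

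Suppose that $\tau<\infty$ and that the limit $g$ extends to a continuous metric on $[0,\tau]\times\T^3$. Take $T>\tau+1$ and $\fK$ containing its values. On $\{t\le t_{i+1}\}$ the function $v_{i+1}$ differs by $O(\mu^\kappa)$ from $(g,0)$, extended by $v_0$ to negative times. Its oscillation at scale $\mu$ and the distance of its metric from $\fK$ thus tend to $0$ as $k\to\infty$, uniformly in $i$.

View \eqref{e:effective} as a linear parabolic system for $v_{i+1}$ without zero-order term. After rescaling, its coefficients are bounded in $\cC^{1/4}$ and its right-hand side tends to $0$ in $\cC^{1/4}$. The interior Schauder estimate on backward cylinders gives $[v_{i+1}]_k\to0$, uniformly in $i$. For large $k$ the procedure therefore never leaves $\cU_k(\rho')$ and passes time $\tau$, a contradiction.

Two subsequences as above can be merged into one, so their limits agree where both are defined. The explosion criterion then shows that $\tau$ depends neither on the subsequence nor on the exponents. This gives convergence in probability.

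For the last claim, take a deterministic $k$ with $v_0\in\cU_k(\rho')$ and let $T_0=\mu_k^4$. The first step is holomorphic in $|\theta|<\Theta_k/2$ and converges uniformly there, so its Taylor coefficients converge.
\end{proof}

\section{Geometric counterterms}\label{s:ward}

The counterterms in \eqref{e:adm} were defined in fixed coordinates, and we have computed none of them. The symmetry of Section~\ref{s:cov} nevertheless determines the form of their divergent part.

\begin{proposition}\label{p:ward}
There is an admissible family $C$ with $C^{(n)}\in\cV_\cov$ for all $n$ and $\eps$.
\end{proposition}

\begin{proof}
Let $n\in\{2,4,6,8\}$ and suppose that $C$ is admissible with $C^{(m)}\in\cV_\cov$ for $m<n$. It suffices to show that the class of $C^{(n)}$ in $\cV^{(n)}/(\cV^{(n)}\cap\cV_\cov)$ converges. Indeed, \eqref{e:adm} then remains true if we replace $C^{(n)}$ by its image under a fixed projection onto $\cV^{(n)}\cap\cV_\cov$. We can then choose the higher orders anew and continue the induction.

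Fix a smooth $u_0=(g_0,Y_0)$ with $Y_0$ a diffeomorphism. Let $u$ and $\tilde u$ solve \eqref{e:sys} with data $u_0$ and $\Psi u_0$. Let $u'$ and $\tilde u'$ be the corresponding solutions with the covariant counterterm $C'=\sum_{m<n}\theta^mC^{(m)}$. At $\theta=0$ they reduce to the deterministic solutions $\bar u$ and $\Psi\bar u$. Take $T_0$ as in Theorem~\ref{t:conv} for both data, and so small that the second component of $\bar u$ stays a diffeomorphism.

For $G\in\cV$, let $\cR_{\bar u}G$ be the solution $h$ of $L_{\bar u}h=G(\bar u)$ with $h(0)=0$. The coefficients of $u$ and $u'$ agree below order $n$, as do those of $\tilde u$ and $\tilde u'$. The term $\ell(C^{(n)})$ first contributes at order $n+1$. Hence
\begin{equation}\label{e:diff}
u^{(n)}-u'^{(n)}=\cR_{\bar u}C^{(n)}\;,\qquad\tilde u^{(n)}-\tilde u'^{(n)}=\cR_{\Psi\bar u}C^{(n)}\;.
\end{equation}

For a test function $\varphi$ on $(0,T_0)\times\T^3$, set $\Phi(u)=\langle\Psi u,\varphi\rangle$. After the change of variables $x\mapsto Y_t(x)$, this is the integral of a smooth function of $(t,x,g,Y,DY)$. So $\Phi$ is smooth near $\bar u$ for the norms of Theorem~\ref{t:conv}. We claim that, for each $\eps$,
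\begin{equation}\label{e:ward}
\E\,\Phi(u')^{(n)}=\E\langle\tilde u'^{(n)},\varphi\rangle\;.
\end{equation}
By Lemma~\ref{l:cov}, $\Phi(u')$ computed with $\xi$ equals $\langle\tilde u',\varphi\rangle$ computed with a white noise $\tilde\xi$, which depends on $\theta$. Let $\mathcal N=1+\|\xi\|+\|\tilde\xi\|$, with norms in $\cC^{-29/8}$ on $[0,T_0]$. Its moments are bounded uniformly in $\theta$. By the implicit function theorem there is $\delta_\eps>0$ with the following property. On the event $|\theta|\mathcal N\le\delta_\eps$, both solutions exist on $[0,T_0]$, the map $Y$ stays a diffeomorphism, and both quantities agree with their Taylor polynomials of degree $n$ up to $O((|\theta|\mathcal N)^{n+1})$. The complement of this event has probability smaller than any power of $\theta$. Taking expectations and letting $\theta\to0$ proves \eqref{e:ward}.

By Theorem~\ref{t:conv}, $\Phi(u)^{(n)}$ and $\langle\tilde u^{(n)},\varphi\rangle$ converge in probability. They are polynomials of degree at most $n$ in $\xi$, so their expectations converge. By \eqref{e:diff} and \eqref{e:ward}, the difference of these expectations is $\Lambda_{u_0,\varphi}(C^{(n)})$, where
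\[
\Lambda_{u_0,\varphi}(G)=\big\langle D\Psi(\bar u)\,\cR_{\bar u}G-\cR_{\Psi\bar u}G\,,\,\varphi\big\rangle\;.
\]
These linear functionals on $\cV$ do not depend on $\eps$. Since $\cV$ is finite-dimensional, $C^{(n)}$ converges modulo their common kernel.

If $G$ lies in this kernel, then $D\Psi(\bar u)\cR_{\bar u}G=\cR_{\Psi\bar u}G$. Differentiating at $t=0$ gives $D\Psi(u_0)G(u_0)=G(\Psi u_0)$ for every $u_0$. By Lemma~\ref{l:class}, $G\in\cV_\cov$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take the constants $c_i^\eps$ given by Proposition~\ref{p:ward}. Part (i) is Theorem~\ref{t:conv}. The same theorem shows that the solution $Y^\eps$ of \eqref{e:Y} started at $Y_0$ converges to a limit $Y$ on $[0,\tau)$, locally in $\cC^{1+\bar\kappa}$. In particular $\tau_Y>0$.

For (ii), let $\tilde\xi_\eps$ be the white noise given by Lemma~\ref{l:cov}. The laws of $(\xi,\tilde\xi_\eps)$ have fixed marginals, so along a subsequence they converge to the law of a pair $(\xi,\tilde\xi)$ of white noises. We show that this is the desired coupling.

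Fix $t>0$ and add an isolated point $\dagger$ to the space of continuous tensors on $[0,t]\times\T^3$. Define measurable functions of the noise as follows. Let $F=Y_*g$ if $t<\tau\wedge\tau_Y$, let $\tilde F=\tilde g$ if $t<\tilde\tau$, and let each equal $\dagger$ otherwise. Set $d(f,\tilde f)=1\wedge\|f-\tilde f\|_\infty$, with $d=0$ if either argument is $\dagger$. This function is bounded and continuous.

By Lemma~\ref{l:cov}, $Y^\eps_*g^\eps$ is the solution of \eqref{e:reg} with data $(Y_0)_*g_0$ and noise $\tilde\xi_\eps$. The law of $\tilde\xi_\eps$ does not depend on $\eps$, so Theorem~\ref{t:conv} applies to both sides and gives
\[
\E\,d\big(F(\xi),\tilde F(\tilde\xi_\eps)\big)\to0\;.
\]
By Lusin's theorem, $F$ and $\tilde F$ are continuous on closed sets of probability arbitrarily close to $1$. As the marginals are fixed, we may pass to the limit and obtain $\E\,d(F(\xi),\tilde F(\tilde\xi))=0$. Applying this to all rational $t$ concludes the proof.
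\end{proof}

\begin{remark}\label{r:finite}
In the proof of Proposition~\ref{p:ward} one may add any fixed element of $\cV_\cov$ to $C^{(2)}$ before choosing the higher orders. The gradients of the volume and of the Einstein--Hilbert action belong to $\cV_\cov$. For each $\theta\ne0$, Theorem~\ref{t:main} therefore also holds with arbitrary multiples of these two functionals added to $S$.
\end{remark}

\end{document}
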